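# The Euclidean distortion of orbit spaces and nonnegatively curved spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quotient of a Hilbert space by a finite group $G$ of isometries embeds into Hilbert space with distortion $O(\sqrt{\log |G|})$. This is sharp, already for cyclic shifts. The quotient of $\mathbb R^n$ by any closed group of isometries embeds with distortion $O(\sqrt{n\log n})$, as does every $n$-dimensional Alexandrov space of nonnegative curvature. For flat tori we obtain the sharp bound $O(\sqrt n)$. Every $N$-point subset of a space of Markov type 2, or of any Hilbert quotient, embeds with distortion $O(\sqrt{\log N})$. This is sharp for $\ell^2(\mathbb Z)/\mathbb Z$.

## 1. Introduction

Let $c_2(X)$ be the least distortion of an embedding of a metric space $X$ into Hilbert space. The basic problem of bilipschitz invariant theory [CIM] is to estimate $c_2(\mathcal H/G)$, where $G$ acts isometrically, with closed orbits, on a Hilbert space $\mathcal H$. Das and Rosendal [DR] recently proved that $c_2(\ell^2(\mathbb Z)/\mathbb Z)=\infty$. A general positive result therefore needs a finiteness assumption. We treat finite groups, finite dimension and finite subsets.

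Below, $C,c>0$ and the constants implicit in $\lesssim$ and $\asymp$ are absolute.

**Finite groups.** The best general bound was $O(|G|^{5/2}\sqrt{\log|G|})$, due to Mixon and Qaddura [MQ]. Blum-Smith, Derksen, Mixon, Qaddura and Vose [BD+] define the *contortion* $\Upsilon(G)$ as the supremum of $c_2(V/G)$ over the finite-dimensional orthogonal representations $V$ of $G$.

**Theorem A.** *If a finite group $G$ of order at least 3 acts isometrically on a Hilbert space $\mathcal H$, then*
$$c_2(\mathcal H/G)\lesssim\sqrt{\log|G|}.$$
*Conversely, $\Upsilon(G)\gtrsim\sqrt{\log|G|/\log\log|G|}$ for every such $G$, and $\Upsilon(G)\asymp\sqrt{\log |G|}$ if $G$ is abelian. For cyclic shifts, $c_2(\mathbb R^N/\mathbb Z_N)\asymp\sqrt{\log N}$.*

For example, weighted graphs on $m$ unlabeled vertices embed with distortion $O(\sqrt{m\log m})$. So do clouds of $m$ points in any dimension, for which the previous bound was $O(m^2)$ [DW+].

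**Finite dimension.** If $G$ is a closed group of isometries of $\mathbb R^n$, then $\mathbb R^n/G$ is an Alexandrov space of nonnegative curvature and dimension at most $n$ [BGP]. Eriksson-Bique [EB] bounded its distortion by a function of $n$ when $G$ is discrete. Zolotov [Zo] did so for all nonnegatively curved Alexandrov spaces. To my knowledge no polynomial bound was known, even for finite $G$.

Let $\theta(X)=\lim_{r\to\infty}\operatorname{vol}B(x,r)/(\omega_nr^n)$ be the asymptotic volume ratio, where $\omega_n$ is the volume of the Euclidean unit ball.

**Theorem B.** *Let $X$ be a complete Alexandrov space of nonnegative curvature and dimension $n\ge1$. Then*
$$c_2(X)\lesssim\sqrt{n\log(n+1)}\qquad\text{and, if }\theta(X)>0,\qquad c_2(X)\lesssim\sqrt{\log(e/\theta(X))}.$$

**Flat tori.** Khot and Naor [KN] found $n$-dimensional flat tori with distortion $\gtrsim\sqrt n$. Haviv and Regev [HR] proved the upper bound $O(n\sqrt{\log n})$, and Agarwal, Regev and Tang [ART] improved it to $O(\sqrt{n\log n})$. We close the gap.

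**Theorem C.** *Every full-rank lattice $L\subset\mathbb R^n$ satisfies $c_2(\mathbb R^n/L)\lesssim\sqrt n$.*

**Finite subsets.** A metric space has *Markov type 2* with constant $M\geq 1$ [Ba] if $\mathbb E\,d(X_0,X_k)^2\le M^2k\,\mathbb E\,d(X_0,X_1)^2$ for every image $(X_k)$ in it of a finite stationary reversible Markov chain. Nonnegatively curved spaces have $M\lesssim1$ [Oh], and $L_p$ has $M\lesssim\sqrt p$ for $p\ge2$ [NPSS].

**Theorem D.** *If $Y$ has $N\ge2$ points and Markov type 2 with constant $M$, then $c_2(Y)\lesssim M\sqrt{\log N}$. Every $N$-point subset of a quotient $\mathcal H/G$ has distortion $\lesssim\sqrt{\log N}$. This order is attained in $\ell^2(\mathbb Z)/\mathbb Z$.*

For general spaces of Markov type 2, I know of no earlier improvement on Bourgain's $O(\log N)$ [Bo]. For $L_p$, Naor and Ren [NR] obtained $p^3(\log N)^{1/2+o(1)}$. Theorem D gives $O(\sqrt{p\log N})$.

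The first bound of Theorem B is within a factor $\sqrt{\log n}$ of optimal, and I do not know whether that factor can be removed. No claim is made about the target dimension or the efficient computation of the embeddings.

**Method.** Section 2 turns bounds on relative entropy into Lipschitz maps. It combines Ball's duality with Markov chains [Ba], the entropy method for random walks (see [BDKY]), and a variant of measured descent [KLMN].

Sections 3–5 use a bounded potential that is monotone in the scale, a Gaussian relative of the packing numbers of Li and Naber [LN]. Each scale is charged only for the drop of this potential. Pairs that see almost no drop at their own scale are separated at a larger one.

Section 6 reweights the Gaussian embeddings of [HR]. Section 7 proves the lower bounds by the Fourier method of [KN].

**Notation.** We write $|xy|$ for distance and $D(p\|q)$ for relative entropy. Square roots of densities of probability measures are unit vectors in $L_2$, and $|p(B)-q(B)|\le\|\sqrt p-\sqrt q\|$ for every event $B$. For unit vectors $u,v$ and $\alpha,\beta\ge0$,
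$$\|\alpha u-\beta v\|\ge\tfrac12\max(\alpha,\beta)\,\|u-v\|.\tag{1}$$
It suffices to embed finite subsets, since $c_2(X)$ is the supremum of their distortions [CIM, Proposition 31].

## 2. From entropy to embeddings

Let $Y$ be a finite metric space. Consider a stationary continuous-time chain on a subset of $Y$, with stationary law $\pi$ and jump rates $b_{xy}/\pi_x$, where $b$ is symmetric. In this section we assume that every such chain satisfies
$$\mathbb E|X_0X_t|^2\le M^2t\sum_{x,y}b_{xy}|xy|^2.\tag{2}$$
Markov type 2 implies (2): sample at multiples of $t/k$ and let $k\to\infty$.

In any quotient $\mathcal H/G$, (2) holds with $M=1$. Indeed, given $X_t$, the points $X_0$ and $X_{2t}$ are independent and identically distributed. Lifting them almost optimally relative to a lift of $X_t$ gives $\mathbb E|X_0X_{2t}|^2\le2\mathbb E|X_0X_t|^2$. Now iterate.

Fix $K\ge1$. Call $E\subset Y$ **$(s,a)$-coded** if there are probability measures $p_x,q_x$ ($x\in E$) on a common space with the following properties for all $x,y\in E$.

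* **(C1)** $D(p_x\|q_y)\le Ka(1+|xy|^2/s^2)$.
* **(C2)** If $|xy|\ge Ks$, there is an event $B$ with $p_{x'}(B)\ge0.9$ for all $x'\in E$ within $5s$ of $x$, and $p_{y'}(B)\le0.1$ for all $y'\in E$ within $5s$ of $y$.

**Lemma 1.** *Let $E$ be $(s,a)$-coded and let $U=\{x\in Y:\operatorname{dist}(x,E)\le2s\}$. There is a map $u$ from $U$ to the unit sphere of Hilbert space with Lipschitz constant at most $L=27M\sqrt{Ka}/s$, such that $\|u(x)-u(y)\|\ge1/2$ whenever $|xy|\ge(K+4)s$.*

*Proof.* Call the latter pairs *far*. Give each point of $U$ the measures of a nearest point of $E$. Then $D(p_x\|q_y)\le Ka(33+2|xy|^2/s^2)$ on $U$, and (C2) holds for far pairs in $U$ with radius $s$ in place of $5s$.

The matrices $\psi_{xy}=\|u(x)-u(y)\|^2$ arising from sphere-valued maps form a compact convex set. If the lemma fails, the minimax theorem gives symmetric weights $b,\alpha\ge0$, with $\alpha$ supported on far pairs, such that
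$$\sum b_{xy}(\psi_{xy}-L^2|xy|^2)+\sum\alpha_{xy}(\tfrac14-\psi_{xy})>0$$
for every such $\psi$. Taking $\psi=0$ shows that we may normalize $\sum\alpha_{xy}=1$. Then
$$\sum b_{xy}|xy|^2<\frac1{4L^2},\qquad \sum b_{xy}\psi_{xy}>\sum\alpha_{xy}\psi_{xy}-\frac14.\tag{3}$$

Run the chain with weights $b$ and $\pi_x=\frac12\sum_y\alpha_{xy}+\frac1{2|U|}$. Put
$$p_x^t=\mathbb E[p_{X_t}\mid X_0=x],\qquad \psi^t_{xy}=\Big\|\sqrt{p^t_x}-\sqrt{p^t_y}\Big\|^2,\qquad T=\frac{L^2s^2}{10M^2}=72.9\,Ka.$$
For $t\le T$, (2) gives $\mathbb E|X_0X_t|^2\le s^2/40$. Thus $e_x=\mathbb P(|X_0X_t|>s\mid X_0=x)$ has $\pi$-mean at most $1/40$. For far pairs, (C2) gives $(\psi^t_{xy})^{1/2}\ge0.8-e_x-e_y$. The marginals of $\alpha$ are at most $2\pi$, so $\sum\alpha_{xy}\psi^t_{xy}\ge0.7^2$. By (3), $\sum b_{xy}\psi^t_{xy}>0.24$.

Let $\bar p=\sum\pi_xp_x$, $f_x=dp^t_x/d\bar p$ and $J(t)=\sum\pi_xD(p^t_x\|\bar p)$. Since $(A-B)\log(A/B)\ge4(\sqrt A-\sqrt B)^2$, for $0<t\le T$ we have
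$$-J'(t)=\frac12\sum b_{xy}\int(f_x-f_y)\log\frac{f_x}{f_y}\,d\bar p\ \ge\ 2\sum b_{xy}\psi^t_{xy}>0.48.$$
Hence $J(0)-J(T)>34Ka$.

On the other hand, a random probability measure $P$ with mean $m$ satisfies $\mathbb ED(P\|q)=\mathbb ED(P\|m)+D(m\|q)$. Apply this conditionally on $X_0$, first with $q=\bar p$ and then with $q=q_{X_0}$:
$$J(0)-J(T)=\mathbb E D(p_{X_T}\|p^T_{X_0})\le\mathbb ED(p_{X_T}\|q_{X_0})\le34Ka.$$
This is a contradiction. ∎

**Proposition 2.** *Let $E_{s,j}\subset Y$ be given for $s\in2^{\mathbb Z}$ and integers $j\ge-1$. Suppose that $E_{s,j}$ is $(s,4^j)$-coded when $j\ge0$, and that*
$$\sum_{s,j}4^j\,\mathbf 1[x\notin E_{s,j}]\le\Lambda\qquad\text{for all }x\in Y.$$
*Then there is a $CM\sqrt{K\Lambda}$-Lipschitz map $\Phi$ from $Y$ to Hilbert space such that $\|\Phi(x)-\Phi(y)\|\ge s/4$ whenever $|xy|\ge(K+4)s$, unless both $x$ and $y$ lie within $s$ of $E_{s,-1}$.*

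*Proof.* For $j\ge0$ take $u_{s,j}$ from Lemma 1, and define the 1-Lipschitz function
$$\chi_{s,j}(x)=\min\big\{s,\ \operatorname{dist}(x,E_{s,j-1}),\ (2s-\operatorname{dist}(x,E_{s,j}))_+\big\}.$$
The map $\chi_{s,j}u_{s,j}$, extended by zero, is $28M\sqrt{K4^j}$-Lipschitz and vanishes on $E_{s,j-1}$. So $\Phi=\bigoplus_{s,\,j\ge0}\chi_{s,j}u_{s,j}$ has the stated Lipschitz bound.

Given $x,y,s$, take the least $j$ such that both points lie within $s$ of $E_{s,j}$. It exists because $E_{s,j}=Y$ for large $j$. If $j\ge0$, then $\chi_{s,j}=s$ at one of the two points, and (1) gives the lower bound. ∎

**Proof of the upper bounds in Theorem D.** Using closed balls in $Y$, put
$$a_s(x)=\sum_{k\ge1}2^{-k}\log\frac{\#B(x,2^ks)}{\#B(x,s)},\qquad E_{s,j}=\{x:a_s(x)\le4^j/64\}.$$
Telescoping gives $\sum_sa_s(x)\le2\log N$, so the sum in Proposition 2 is $O(\log N)$.

Let $p_x$ be uniform on $B(x,s)$, and let $q_y=\sum_{k\ge1}2^{-k}\operatorname{Unif}B(y,2^ks)$. If $k\ge1$ is least with $2^ks\ge s+|xy|$, then $B(x,s)\subset B(y,2^ks)\subset B(x,2^{k+1}s)$. Therefore
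$$D(p_x\|q_y)\le k\log2+2^{k+1}a_s(x).$$
This gives (C1) with $K=13$, and the event $B(x,6s)$ gives (C2).

Given $x\ne y$, choose $s$ with $17s\le|xy|<34s$. Let $x',y'$ lie within $s$ of $x,y$. The balls $B(x',s)$ and $B(y',s)$ are disjoint, and both lie within $64s$ of either center. The center of the smaller one thus has $a_s\ge(\log 2)/64$, so it is not in $E_{s,-1}$. Proposition 2 gives $\|\Phi(x)-\Phi(y)\|\ge|xy|/136$. ∎

## 3. A monotone potential

In Sections 3–5, $X$ is as in Theorem B. We use the following standard facts [BGP]. The space $X$ is proper and geodesic. For $n$-dimensional Hausdorff measure, the ratio $\operatorname{vol}B(x,r)/(\omega_nr^n)$ lies in $(0,1]$ and is nonincreasing in $r$ (Bishop–Gromov). If $z$ lies on a geodesic from $o$ to $w$ with $|oz|=\lambda|ow|$, then for every $v$,
$$|vz|^2\ge(1-\lambda)|vo|^2+\lambda|vw|^2-\lambda(1-\lambda)|ow|^2.\tag{4}$$

For $0<\lambda\le1$, let $\gamma_{o,\lambda}(w)$ be such a point $z$. By measurable selection we take it to be Borel in $w$. Write
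$$h_{xy}(z)=|yz|^2-|xz|^2.$$
One application of (4) gives
$$h_{xy}(\gamma_{x,\lambda}w)\ge\lambda h_{xy}(w)+(1-\lambda)|xy|^2.\tag{5}$$
For $z=\gamma_{x,\lambda}w$ and $z'=\gamma_{y,\lambda}w'$, applying (4) along both geodesics gives
$$|zz'|^2\ge\lambda^2|ww'|^2+(1-\lambda)^2|xy|^2+\lambda(1-\lambda)\big(h_{xy}(w)-h_{xy}(w')\big).\tag{6}$$
In particular, $\gamma_{o,\lambda}$ has a $\lambda^{-1}$-Lipschitz inverse on its image.

Fix $\eta=10^{-5}$ and put $g_{x,r}(z)=e^{-|xz|^2/r^2}$. Suppose that for each $r>0$ we have a class $\mathcal M_r$ of Borel measures on $X$, a member $\mu_r\in\mathcal M_r$, and a Markov kernel $T_r$ on $X$. Define
$$F_r(x)=\log\sup_{\nu\in\mathcal M_r}\int g_{x,r}\,d\nu,\qquad Z_r(x)=\int g_{x,r}\,d\mu_r,\qquad q_{x,r}=\frac{g_{x,r}\,\mu_r}{Z_r(x)}.$$
For $\Lambda\ge1$, call these data a **$\Lambda$-system** if the following hold.

* **(S1)** Each $\gamma_{o,\lambda}$ pushes $\mathcal M_r$ forward into $\mathcal M_{\lambda r}$.
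* **(S2)** If $\nu,\nu'\in\mathcal M_r$ and $A,A'$ are Borel sets at distance more than $\eta r$, then $\nu|_A+\nu'|_{A'}\in\mathcal M_r$.
* **(S3)** $0\le F_r\le\Lambda$ and $\log Z_r\ge F_r-\eta$.
* **(S4)** $\nu T_r\le2\mu_r$ for all $\nu\in\mathcal M_r$. There is $\delta\in[0,1]$ such that, for all $x$ and $r$, the kernel $T_r$ moves points by at most $\delta r$ and $\delta\int|xz|\,dq_{x,r}(z)\le r$.

Theorem B follows from the next two statements.

**Theorem 3.** *If $X$ has a $\Lambda$-system, then $c_2(X)\lesssim\sqrt\Lambda$.*

**Lemma 4.** *$X$ has a system with $\Lambda\lesssim n\log(n+1)$. If $\theta=\theta(X)>0$, it has one with $\Lambda=\log(e/\theta)$.*

*Proof of Lemma 4.* For the second claim, take $\mu_r=\theta^{-1}(\sqrt\pi r)^{-n}\operatorname{vol}$ and $\mathcal M_r=\{\nu:\nu\le\mu_r\}$, with $T_r$ the identity and $\delta=0$. The Lipschitz inverse of $\gamma_{o,\lambda}$ gives (S1). Bishop–Gromov gives $1\le Z_r=e^{F_r}\le1/\theta$. The other conditions are immediate.

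For the first claim, let $\delta=c_0/n$, where $c_0$ is a small absolute constant. Put $\tau=\delta r/4$ and $\rho=\eta\tau/(100n)$. Let $\mathcal M_r$ consist of the measures giving mass at most 1 to every Borel set of diameter at most $\rho$. Then (S1) and (S2) hold, and Dirac masses show that $F_r\ge0$.

By Bishop–Gromov, for integers $k\geq1$ the ball $B(x,kr)$ is covered by $(9kr/\rho)^n$ sets of diameter at most $\rho$. Summing over annuli, every $\nu\in\mathcal M_r$ satisfies
$$\int\sqrt{g_{x,r}}\,d\nu\le(Cn^2/\delta)^n=:e^\Lambda.\tag{7}$$
Thus $F_r\le\Lambda\lesssim n\log(n+1)$. Choose $c_0$ so that $\delta\sqrt\Lambda\le\eta/10$ for all $n$.

Let $p$ range over a maximal $\tau$-separated set. Put $\varphi_p(z)=(2-|pz|/\tau)_+$ and $\chi_p=\varphi_p^n/\sum_{p'}\varphi_{p'}^n$. On a nonempty set $A$ of diameter at most $\rho$, at most $13^n$ of the $\varphi_p$ are nonzero. The vectors $u=(\sup_A\varphi_p)_p$ and $v=(\inf_A\varphi_p)_p$ therefore satisfy $\|u\|_n\ge1$ and $\|u-v\|_n\le13\rho/\tau$. Hence
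$$\sum_p\sup_A\chi_p\le\big(\|u\|_n/\|v\|_n\big)^n\le(1-13\rho/\tau)^{-n}\le e^{\eta/4}.$$

Choose $\nu_p\in\mathcal M_r$ so that $m_p=\int\chi_p\,d\nu_p$ is within a factor $e^{\eta/4}$ of its supremum. Set
$$\mu_r=e^{-\eta/4}\sum_p\chi_p\nu_p,\qquad T_r(z,\cdot)=\sum_p\chi_p(z)\,\frac{\chi_p\nu_p}{m_p}.$$
The preceding estimate shows that $\mu_r\in\mathcal M_r$. The kernel $T_r$ moves points by at most $4\tau=\delta r$, and $\nu T_r\le e^{\eta/2}\mu_r$ for all $\nu\in\mathcal M_r$.

Suppose that $\nu\in\mathcal M_r$ and $\int g_{x,r}\,d\nu\ge1/2$. By (7) and Jensen's inequality, $|xz|$ has mean at most $2r\sqrt\Lambda$ under the normalization of $g_{x,r}\nu$. By Jensen again,
$$Z_r(x)\ge e^{-\eta/2}\int e^{-(|xz|+\delta r)^2/r^2}d\nu\ge e^{-\eta/2-4\delta\sqrt\Lambda-\delta^2}\int g_{x,r}\,d\nu\ge e^{-\eta}\int g_{x,r}\,d\nu.$$
This proves (S3). The bound on the mean now applies to $\nu=\mu_r$, which completes (S4). ∎

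Fix a $\Lambda$-system. Since $g_{x,\lambda r}\circ\gamma_{x,\lambda}=g_{x,r}$, the potential $F_r(x)$ is nonincreasing in $r$. So is its average over smaller scales,
$$\bar F_r=\sum_{k\ge1}2^{-k}F_{2^{-k-1}r}.$$
Define the *drop* $a_r=\bar F_r-F_r\ge0$. Telescoping, and the identity $\bar F_{2r}=\frac12F_{r/2}+\frac12\bar F_r$, give respectively
$$\sum_{R\in2^{\mathbb Z}}a_R\le3\Lambda,\qquad \bar F_{2^{-m}R}-F_R\le2^ma_R\quad(m=0,1,2,\dots).\tag{8}$$

## 4. Consequences of a small drop

The key estimate says that $q_{x,R}$ is nearly centered at $x$ unless the potential drops. Otherwise, contracting it toward a nearby point would make $F(x)$ larger at a smaller scale.

**Lemma 5.** *Let $x,y\in X$ and $0<r\le R$. Let $w$ have law $q_{x,R}$, and put $z=\gamma_{x,r/R}(w)$. Then*
$$\log\mathbb Ee^{h_{xy}(w)/(rR)}\le\log\mathbb Ee^{h_{xy}(z)/r^2}\le\bar F_r(x)-F_R(x)+\eta+8|xy|^2/r^2.$$

*Proof.* The first inequality follows from (5). Let $d=|xy|$, and let $y_k$ be the point at distance $2^{-k}d$ from $x$ on a fixed geodesic to $y$. Put $h_k=h_{xy_k}$. For $k\ge1$ define
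$$\lambda_k=\frac1{2^{k+1}-2},\qquad V_k=\frac{h_{k-1}-h_k}{\lambda_k}-h_k.$$
Then $2^{-k}V_k=(2-2^{1-k})h_{k-1}-(2-2^{-k})h_k$. Since $h_k\to0$ pointwise, $\sum_{k\ge1}2^{-k}V_k=h_{xy}$.

Let $v\in X$ and $v'=\gamma_{y_k,\lambda_k}(v)$. As $y_k$ is a midpoint of $x$ and $y_{k-1}$, (4) and then (5) give
$$\begin{aligned}|xv'|^2&\le|y_kv'|^2-h_{y_ky_{k-1}}(v')+2\cdot4^{-k}d^2\\&\le\lambda_k^2|y_kv|^2-\lambda_k(h_{k-1}-h_k)(v)+2\cdot4^{-k}d^2.\end{aligned}$$
Since $\lambda_k\ge2^{-k-1}$, this yields
$$V_k(v)-|xv|^2\le8d^2-|xv'|^2/\lambda_k^2.$$
By (S1), every $\nu\in\mathcal M_r$ therefore satisfies
$$\int e^{V_k/r^2}g_{x,r}\,d\nu\le\exp\big(8d^2/r^2+F_{2^{-k-1}r}(x)\big).$$
Hölder's inequality with weights $2^{-k}$ gives $\int e^{h_{xy}/r^2}g_{x,r}\,d\nu\le\exp(8d^2/r^2+\bar F_r(x))$.

Finally, $z$ has law $g_{x,r}\nu/Z_R(x)$ with $\nu=(\gamma_{x,r/R})_*\mu_R\in\mathcal M_r$. Now apply (S3). ∎

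Since $Z_R(y)/Z_R(x)=\int e^{-h_{xy}/R^2}dq_{x,R}$, Jensen's inequality and the case $r=R$ give
$$\log Z_R(y)\ge\log Z_R(x)-a_R(x)-\eta-8|xy|^2/R^2.\tag{9}$$

**Lemma 6.** *Let $a\ge1$ and $s=R\sqrt a$. Every finite set $E\subset\{x:a_R(x)\le a\}$ is $(s,a)$-coded, with an absolute constant $K$.*

*Proof.* Put $r=R/2$. For $x\in E$, sample $w$ from $q_{x,R}$, put $z=\gamma_{x,1/2}(w)$, and sample $\zeta$ from $T_r(z,\cdot)$. Let $p_x$ be the law of $\zeta$, and let $q_x=q_{x,r}$.

Let $y\in E$ and $d=|xy|$. By (8), $\bar F_r-F_R\le2a$ on $E$. Thus Lemma 5, (9) and (S4) give respectively
$$\log\mathbb Ee^{h_{xy}(z)/r^2}\le3a+\frac{8d^2}{r^2},\qquad\Big|\log\frac{Z_R(y)}{Z_R(x)}\Big|\le2a+\frac{8d^2}{R^2},\qquad\mathbb E\big||y\zeta|^2-|yz|^2\big|\le2rd+3r^2.\tag{10}$$
Also $\log Z_r(y)\le\log Z_R(y)+3a$.

*Proof of (C1).* Let $\nu=(\gamma_{x,1/2})_*\mu_R$. The pair $(z,\zeta)$ has density $g_{x,r}(z)/Z_R(x)$ with respect to $\nu(dz)T_r(z,d\zeta)$. Compare it with the measure of density $g_{y,r}(\zeta)/(2Z_r(y))$, whose second marginal is at most $q_y$ by (S4). The data processing inequality and (10) give
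$$D(p_x\|q_y)\le\frac{\mathbb E(|y\zeta|^2-|xz|^2)}{r^2}+\log\frac{2Z_r(y)}{Z_R(x)}\lesssim a+\frac{d^2}{r^2}\lesssim a\Big(1+\frac{d^2}{s^2}\Big).$$

*Proof of (C2).* Define scores $\sigma_y(v)=|yv|^2+\frac12R^2\log Z_R(y)$. By (5),
$$\sigma_y(z)-\sigma_x(z)\ge\frac{d^2}2-\frac{R^2}2\log\frac{dq_{y,R}}{dq_{x,R}}(w).$$
By Markov's inequality and (10), each of the following has probability at least $0.99$:

* the likelihood ratio above is at most $100$;
* $h_{xy}(z)\le C(s^2+d^2)$;
* $|h_{xy}(\zeta)-h_{xy}(z)|\le 200rd+600r^2$.

So for all $x,y\in E$, with $p_x$-probability at least $0.97$,
$$\tfrac14|xy|^2-Cs^2\le\sigma_y-\sigma_x\le C(s^2+|xy|^2).$$
Now suppose $|xy|\ge Ks$, and let $x'\in E$ lie within $5s$ of $x$. Apply the lower bound to $(x',y)$ and the upper bound to $(x',x)$. If $K$ is large, then $\sigma_x<\sigma_y$ with $p_{x'}$-probability at least $0.94$. By symmetry, the event $\{\sigma_x<\sigma_y\}$ satisfies (C2). ∎

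For $0<\rho\le R$, call $x$ **steady on $[\rho,R]$** if $\bar F_\rho(x)-F_R(x)\le1/100$. This property passes to subintervals. Put $H_R(x,y)=\|\sqrt{q_{x,R}}-\sqrt{q_{y,R}}\|$ and $\varepsilon=10^{-6}$.

**Lemma 7.** *Let $x,y$ be steady on $[\rho,R]$, with $d=|xy|\ge\rho$. Then $R\,H_R(x,y)\le200d$. If also $d\le\varepsilon R$, then $R\,H_R(x,y)\ge\varepsilon d$.*

*Proof.* Write $h=h_{xy}$. The upper bound is trivial if $d\ge R$. Otherwise Lemma 5, with $r=d$, gives $\int e^{h/(dR)}dq_{x,R}\le e^9$. Hence $\int h_+^2\,dq_{x,R}\le2e^9d^2R^2$. On $\{h\ge0\}$ we have
$$0\le\sqrt{g_{x,R}}-\sqrt{g_{y,R}}\le\sqrt{g_{x,R}}\;h/(2R^2).$$
Together with the symmetric estimate on $\{h<0\}$, this gives
$$\|\sqrt{g_{x,R}}-\sqrt{g_{y,R}}\|^2_{L_2(\mu_R)}\le e^9(d/R)^2\max(Z_R(x),Z_R(y)).$$
The upper bound follows from (1).

For the lower bound, suppose that $d\le\varepsilon R$ and $H_R(x,y)<\varepsilon d/R$. Put $r=2000d$ and $\lambda=r/R\le1/2$. The upper bound at scale $r$ gives $H_r(x,y)\le1/10$. We will contradict this.

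Write $dq_{y,R}/dq_{x,R}=e^{-(h-b)/R^2}$, where $b$ is a constant. Then
$$H_R(x,y)^2=\int\big(1-e^{-(h-b)/2R^2}\big)^2dq_{x,R}=\int\big(1-e^{(h-b)/2R^2}\big)^2dq_{y,R}.$$
Outside $S=\{|h-b|\le d^2/(8\lambda)\}$, both integrands are at least $(d/64000R)^2$. So both measures give $S$ mass at least $0.9$.

Let $A$ and $B$ be the closures of $\gamma_{x,\lambda}(S)$ and $\gamma_{y,\lambda}(S)$. By (6),
$$\operatorname{dist}(A,B)^2\ge(1-\lambda)^2d^2-(1-\lambda)d^2/4\ge d^2/8.$$
Their $d/10$-neighborhoods $A^+$ and $B^+$ are thus disjoint. Since $d/10>\eta r$, (S1) and (S2) show that
$$\big((\gamma_{x,\lambda})_*\mu_R\big)|_A+\mu_r|_{X\setminus A^+}\in\mathcal M_r.$$
Integrating $g_{x,r}$ against this measure gives
$$e^{F_r(x)}\ge0.9\,Z_R(x)+Z_r(x)\,q_{x,r}(X\setminus A^+).$$
By steadiness and (S3), both $Z_R(x)$ and $Z_r(x)$ are at least $e^{F_r(x)-0.02}$. Hence $q_{x,r}(A^+)>3/4$. Likewise $q_{y,r}(B^+)>3/4$. So $H_r(x,y)>1/2$, a contradiction. ∎

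## 5. Proof of Theorem 3

Let $Y\subset X$ be finite. Take $K$ from Lemma 6 and put $L=\max(K+4,\ 8+1600/\varepsilon)$. Fix an integer $m$, an absolute constant, with $2^m\sqrt\eta\ge48L/\varepsilon$. The *scale* of a pair $x\ne y$ is the $s\in2^{\mathbb Z}$ with $Ls\le|xy|<2Ls$. Let $\mathcal S$ be the finite set of scales of pairs in $Y$.

**Step 1: pairs with a definite drop.** Put
$$E_{s,-1}=\{x\in Y:a_{2^ms}(x)\le2^{-m}\eta\},\qquad E_{s,j}=\{x\in Y:a_{2^{-j}s}(x)\le4^j\}\quad(j\ge0).$$
By (8), the sum in Proposition 2 is $O(\Lambda)$. Lemma 6 and Ohta's bound $M\lesssim1$ supply the other hypotheses. We obtain an $O(\sqrt\Lambda)$-Lipschitz map $\Phi$ with $\|\Phi(x)-\Phi(y)\|\ge|xy|/(8L)$, except possibly when $x$ and $y$ both lie within $s$ of $E_{s,-1}$, where $s$ is their scale.

**Step 2: one map for each level of the potential.** For $\ell\in\eta\mathbb Z\cap[-1,\Lambda]$ define
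$$\begin{aligned}R_\ell(x)&=\min\big\{2^m\max\mathcal S,\ \inf\{r+|xv|:r>0,\ v\in X,\ F_r(v)<\ell\}\big\},\\ \rho_\ell(x)&=\min\{s\in\mathcal S:\bar F_s(x)\le\ell+1/100\},\end{aligned}$$
with $\inf\emptyset=\min\emptyset=\infty$. The function $R_\ell$ is 1-Lipschitz. For $R\in2^{\mathbb Z}$ let
$$Y_{\ell,R}=\{x\in Y:\rho_\ell(x)\le R<R_\ell(x)\}.$$
Each $x\in Y_{\ell,R}$ has $F_R(x)\ge\ell$, so it is steady on $[\rho_\ell(x),R]$.

Scan $Y_{\ell,R}$ in order of increasing $\rho_\ell$. Keep $x$ if its distance from every point already kept exceeds $\rho_\ell(x)$. Let $N_{\ell,R}$ be the resulting set. Distinct points of $N_{\ell,R}$ are farther apart than both of their $\rho_\ell$-values. By Lemma 7, the map $x\mapsto R\sqrt{q_{x,R}}$ is 200-Lipschitz on $N_{\ell,R}$.

Lipschitz maps from subsets of a nonnegatively curved space into Hilbert space extend with the same constant [LS]. Extending and then projecting onto the ball of radius $R$, we get a 200-Lipschitz extension $\phi_{\ell,R}$ to $Y$ with $\|\phi_{\ell,R}\|\le R$.

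Let $\vartheta:\mathbb R\to[0,1]$ be 1-Lipschitz, equal to 1 on $[2,8]$ and zero outside $(1,9)$. Set
$$\Psi_\ell(x)=\bigoplus_{R\in2^{\mathbb Z}}\vartheta\big(R_\ell(x)/R\big)\,\phi_{\ell,R}(x).$$
Each summand is 201-Lipschitz, and at most four are nonzero at any point. So $\Psi_\ell$ is $O(1)$-Lipschitz, and $\Psi=\bigoplus_\ell\Psi_\ell$ is $O(\sqrt\Lambda)$-Lipschitz.

**Step 3: $\Psi$ separates the remaining pairs.** Let $x,y$ have distance $d$ and scale $s$, and let $x',y'\in E_{s,-1}$ lie within $s$ of them. Put $R_0=2^ms$, so that $\sqrt\eta R_0\ge24d/\varepsilon$. By (9) and (S3),
$$F_{R_0}(v)\ge F_{R_0}(x')-11\eta\qquad\text{whenever }|vx'|\le\sqrt\eta R_0.\tag{11}$$
The same holds with $y'$ in place of $x'$.

Choose $\ell\in\eta\mathbb Z$ with $11\eta\le F_{R_0}(x')-\ell<12\eta$. Then (11) and the monotonicity of $F$ give $R_\ell(x')\ge\sqrt\eta R_0$. Also $F_{R_0}(y')\le\ell+23\eta$. By (8), $\bar F_s\le\ell+24\eta$ at both $x'$ and $y'$. Hence $\rho_\ell(x'),\rho_\ell(y')\le s$.

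Choose $R\in2^{\mathbb Z}$ with $3R\le R_\ell(x')<6R$. Then $R>4d/\varepsilon$, so $R_\ell/R\in[2,7]$ at each of $x,y,x',y'$. In particular $x',y'\in Y_{\ell,R}$. By the construction of $N_{\ell,R}$, it contains points $x'',y''$ within $s$ of $x',y'$ whose $\rho_\ell$-values are at most $s$. They are steady on $[s,R]$, and $s\le|x''y''|\le\varepsilon R$. Lemma 7 gives
$$\|\Psi(x)-\Psi(y)\|\ge\|\phi_{\ell,R}(x)-\phi_{\ell,R}(y)\|\ge\varepsilon(d-4s)-800s\ge\varepsilon d/2.$$
Thus $\Phi\oplus\Psi$ has distortion $O(\sqrt\Lambda)$. This proves Theorem 3 and Theorem B. ∎

**Proof of the upper bound in Theorem A.** A finite group of isometries has a fixed point, so we may assume that the action is linear. Finitely many orbits span a finite-dimensional invariant subspace $V$, and $\theta(V/G)\ge1/|G|$. Apply Theorem B. ∎

## 6. Flat tori

This section proves Theorem C and is independent of Sections 2–5. For a positive definite matrix $\Sigma$, put
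$$\rho_\Sigma(x)=\sum_{z\in L+x}e^{-z^T\Sigma^{-1}z/2},$$
and let $\mathcal D_{x,\Sigma}$ be the corresponding probability measure on $L+x$. We write $t$ for $\Sigma=tI$. Let $f_t=\rho_t/\rho_t(0)$ and $\psi_t=-2t\log f_t$.

Poisson summation gives $\rho_\Sigma(x)\le\rho_\Sigma(0)$ and $f_t(x)=\mathbb E\cos\langle\xi,x\rangle$. Here $\xi\in2\pi L^*$ has weights proportional to $e^{-t|\xi|^2/2}$. Completing the square shows that $\mathbb Ee^{\langle\xi,x\rangle}\le e^{|x|^2/2t}$. Put
$$B_t=t\,\mathbb E\xi\xi^T=-t\nabla^2\log\rho_t(0)=I-\operatorname{Cov}(\mathcal D_{0,t})/t.$$
Then $0\le B_t\le I$, with $B_t\to I$ as $t\to0$ and $B_t\to0$ as $t\to\infty$. The Taylor bounds for cosine give
$$\tfrac12x^TB_tx-C|x|^4/t\le t(1-f_t(x))\le\tfrac12|x|^2.\tag{12}$$

We use two results of Regev and Stephens-Davidowitz [RS, Propositions 3.1 and 4.2].

* For all $x$, $-t\nabla^2\log\rho_t(x)\le B_t$. Consequently $0\le\psi_t(x)\le x^TB_tx$.
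* The ratio $\rho_\Sigma(x)/\rho_\Sigma(0)$ is nondecreasing in $\Sigma$. Applying this to the dual lattice and expanding at $0$ shows that $\operatorname{Cov}(\mathcal D_{0,\Sigma})$ is nondecreasing in $\Sigma$.

**Lemma 8.** *There is a sequence $t_j=2^jt_0$ ($j\in\mathbb Z$) such that, with $B_j=B_{t_j}$ and $\|\cdot\|_1$ the trace norm, the numbers*
$$b_j=\operatorname{tr}(B_j-B_j^2)+\|B_j-B_{j+1}\|_1$$
*satisfy $\sum_jb_j\le10n$.*

*Proof.* Let $g$ be a standard Gaussian vector. Modulo $L$, the vector $\sqrt t\,g$ has density $p_t=(2\pi t)^{-n/2}\rho_t$, which solves $\partial_tp=\frac12\Delta p$. Put $S(g)=-\sqrt t\,\nabla\log\rho_t(\sqrt t\,g)$ and $A=\nabla S$. Integration by parts on the torus gives
$$M_t:=\mathbb EA=\mathbb ESS^T,\qquad\text{so}\qquad 0\le M_t\le B_t.$$
For a directional derivative $u=\partial_vp$, we have $(\partial_t-\frac12\Delta)(u^2/p)=-p|\nabla(u/p)|^2$. Integrating gives $tM_t'=M_t-\mathbb EA^2$.

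The function $\langle v,S(g)-M_tg\rangle$ is orthogonal to all affine functions of $g$. By its Hermite expansion, its Gaussian Dirichlet energy is at least twice its variance. That is, $\mathbb EA^2-M_t^2\ge2(M_t-M_t^2)$. Hence $-tM_t'\ge M_t-M_t^2\ge0$. So $M_t$ is nonincreasing, and
$$\int_0^\infty\operatorname{tr}(M_t-M_t^2)\,\frac{dt}t\le n.$$

Next consider
$$e(t)=\log p_t(0)-\int p_t\log p_t=\frac{\mathbb E\psi_t(\sqrt t\,g)}{2t}\in[0,n/2].$$
The heat equation gives $e'(t)=\operatorname{tr}(M_t-B_t)/(2t)$. Thus $\int_0^\infty\operatorname{tr}(B_t-M_t)\,dt/t\le n$.

Adding the two bounds and averaging over $t_0$, we find $t_0$ with $\sum_j\operatorname{tr}(B_j-M_{t_j}^2)\le3n$. Each summand bounds both $\operatorname{tr}(B_j-B_j^2)$ and $\|B_j-M_{t_j}\|_1$. Since $\sum_j\|M_{t_j}-M_{t_{j+1}}\|_1\le n$, the lemma follows. ∎

Write $f_j,\psi_j$ for $f_{t_j},\psi_{t_j}$, and let $d(x)=\operatorname{dist}(x,L)$. Put $w_j=\sum_{i\le j}2^{(i-j)/2}b_i$, so that $\sum_jw_j\lesssim n$.

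**Lemma 9.** *There is an absolute constant $C_0$ such that $d(x)^2\le C_0(\psi_j(x)+t_jw_j)$ for all $x$ and $j$.*

*Proof.* For $0\le W\le I$, define $\Sigma^{-1}=(I-W/2)/t$, so that $\Sigma\le2tI$. Jensen's inequality gives
$$\mathbb E_{\mathcal D_{x,t}}\frac{z^TWz}{4t}\le\log\frac{\rho_\Sigma(x)}{\rho_t(x)}\le\frac{\psi_t(x)}{2t}+\log\frac{\rho_\Sigma(0)}{\rho_t(0)}.$$
By Jensen again, and the monotonicity of the covariance,
$$\log\frac{\rho_\Sigma(0)}{\rho_t(0)}\le\mathbb E_{\mathcal D_{0,\Sigma}}\frac{z^TWz}{4t}\le\frac12\operatorname{tr}\big(W(I-B_{2t})\big).$$

Take $t=t_j$ and $W=\min(8B_{j-1},I)$, defined spectrally. Then $\operatorname{tr}(W(I-B_{j+1}))\le8(b_{j-1}+b_j)$. So some $z\in L+x$ satisfies
$$z^TWz\le2\psi_j(x)+\beta_j^2,\qquad\text{where }\beta_j=4\sqrt{t_j(b_{j-1}+b_j)}.$$
Let $x'$ be the projection of $z$ onto the eigenspaces of $B_{j-1}$ with eigenvalue at most $1/8$. Then
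$$z^TWz=8x'^TB_{j-1}x'+|z-x'|^2\ge8\psi_{j-1}(x')+|z-x'|^2.$$
Hence $\sqrt{\psi_{j-1}(x')}\le\frac12\sqrt{\psi_j(x)}+\beta_j$ and $d(x)\le d(x')+2\sqrt{\psi_j(x)}+\beta_j$. Combining these,
$$d(x)-4\sqrt{\psi_j(x)}\le d(x')-4\sqrt{\psi_{j-1}(x')}+5\beta_j.$$
Iterate. Since $B_i\to I$ as $i\to-\infty$, we reach $x'=0$ after finitely many steps. So $d(x)\le4\sqrt{\psi_j(x)}+5\sum_{i\le j}\beta_i$. By Cauchy–Schwarz, the sum is at most $C\sqrt{t_jw_j}$. ∎

**Proof of Theorem C.** Set
$$Q(x)=\sum_jw_{j+1}t_j(1-f_j(x)).$$
Each $f_j$ is positive definite, so $Q(x-y)$ is a squared Hilbert distance on the torus. By (12), $Q(x)\lesssim n\,d(x)^2$. It remains to prove that $Q(x)\gtrsim d(x)^2$.

Assume $|x|=d(x)=d>0$, and let $\kappa$ be a large absolute constant. Take the largest $j$ such that $t_j\le\kappa d^2$ and $C_0t_jw_j\le d^2/2$. By Lemma 9, $\psi_j(x)\ge d^2/(2C_0)$. Hence $1-f_j(x)\gtrsim1$. If $C_0t_{j+1}w_{j+1}>d^2/2$, the $j$-th term of $Q(x)$ is already $\gtrsim d^2$.

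Otherwise $t_j>\kappa d^2/2$. We have $x^TB_jx\ge\psi_j(x)\ge d^2/(2C_0)$. Let $k>j$ be the first index with $x^TB_kx<d^2/(4C_0)$. Then $\sum_{j\le i<k}b_i\ge1/(4C_0)$. For these $i$, (12) gives $t_i(1-f_i(x))\ge d^2/(16C_0)$ if $\kappa$ is large. Since $w_{i+1}\ge b_i/\sqrt2$, we again get $Q(x)\gtrsim d^2$. ∎

## 7. Lower bounds

**Abelian groups.** Let $A$ be a finite abelian group, written additively. We may assume that $m=\log|A|$ is large, and we keep $m$ fixed.

While some integer $1\le t\le\sqrt m$ satisfies $1<|tA|<\exp(m/(6t^{3/2}))$, replace $A$ by $A/tA$. Each $t$ is used at most once and $\sum t^{-3/2}<3$, so the final group has order at least $e^{m/2}$. Its representations are also representations of the original group. Let $q$ be its exponent.

Choose $k=\lceil8m\rceil$ independent uniform characters $\chi_1,\dots,\chi_k$. We claim that, for a small absolute $c$, with positive probability
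$$\prod_i\chi_i^{w_i}\ne1\qquad\text{for all }w\in\mathbb Z^k\setminus q\mathbb Z^k\text{ with }|w|^2\le cm.\tag{13}$$
If such a $w$ has greatest common divisor $t$, then $t\le\sqrt m$ and $tA\neq0$. The product is then trivial with probability $1/|tA|\le\exp(-m/(6t^{3/2}))$.

Put $u=c/t^2$. Since $\|w/t\|_1\le um$, the number of these $w$ is at most
$$u^{-um}\Big(\frac{1+u}{1-u}\Big)^k\le\exp\frac{m}{12t^{3/2}}$$
when $c$ is small. So (13) fails with probability at most $\sqrt m\exp(-m^{1/4}/12)<1$.

Fix characters satisfying (13), and let $A$ act on $\mathbb C^k$ through them. It preserves the set $T$ of vectors whose coordinates are $q$-th roots of unity. Let $f$ be a 1-Lipschitz map from $T/A$ to Hilbert space, viewed as an invariant function on $T$.

By (13), each nonzero Fourier frequency $w$ of $f$, represented with $|w_i|\le q/2$, has $|w|^2>cm$. Let $\tau_i$ rotate the $i$-th coordinate by $2\pi/q$. Parseval's identity gives
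$$\frac{16cm}{q^2}\operatorname{Var}f\le\sum_i\mathbb E\|f(\tau_ix)-f(x)\|^2\le\frac{4\pi^2k}{q^2}.$$
Thus $\operatorname{Var}f\lesssim1$.

For independent uniform $x,y\in T$, Hoeffding's lemma gives
$$\mathbb E\max_{g\in A}\operatorname{Re}\langle x,gy\rangle\le\sqrt{2km}\le k/2.$$
So the mean squared distance in $T/A$ is at least $k$. Therefore $c_2(\mathbb C^k/A)\ge c_2(T/A)\gtrsim\sqrt m$.

**Cyclic shifts.** If $A=\mathbb Z_N$, no replacement occurs above. By (13), the $2k$ characters $\chi_i^{\pm1}$ are distinct. So $\mathbb C^k$ is a real subrepresentation of $\mathbb R^N$, and $c_2(\mathbb R^N/\mathbb Z_N)\gtrsim\sqrt{\log N}$.

**General finite groups.** Contortion does not increase on passing to a quotient group. The same holds for a subgroup $P\le G$. Indeed, embed a representation $V$ of $P$ in a representation $W$ of $G$. For large $t$, the map $x\mapsto(x,t\mathbf 1_P)$ embeds any given bounded subset of $V/P$ isometrically into $(W\oplus\ell^2(G))/G$.

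Sabatini [Sa] proved that $G$ has a nilpotent subgroup $P$ of class at most 2 with $\log|P|\gtrsim\log|G|/\log\log|G|$. One of the abelian groups $[P,P]$ and $P/[P,P]$ has order at least $\sqrt{|P|}$. The abelian case now completes Theorem A. ∎

**The bilateral shift.** Take $A=\mathbb F_2^l$. Then $T/A$ has at most $2^k$ points and distortion $\gtrsim\sqrt k$. Up to scaling, it is the subset $\mathbb Z^k/L$ of the flat torus $\mathbb R^k/L$, where $L\subset\mathbb Z^k$ is the preimage of the image of $A$ in $\mathbb F_2^k$.

By [DR, Corollary 4.2], every finite subset of a flat torus embeds into $\ell^2(\mathbb Z)/\mathbb Z$ with distortion arbitrarily close to 1. Taking $k\asymp\log N$ with $2^k\le N$ completes Theorem D. ∎
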